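\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title[Quasi-isometries of complex nilpotent groups]{Scaled Approximations and Quasi-Isometries of Complex Nilpotent Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Quasi-isometric simply connected nilpotent Lie groups are conjectured to be isomorphic. We prove this whenever one of the two groups is a complex Lie group, with no restriction on its class, its dimension, or the existence of a grading. In fact, modulo the center, every quasi-isometry stays within subpolynomial distance of an isomorphism. The proof approximates a quasi-isometry at all dyadic scales, one central extension at a time. As an application, we find a torsion-free nilpotent group which is not bilipschitz equivalent to any of its proper subgroups of finite index. Thus two cocompact lattices in one connected Lie group need not be bilipschitz equivalent, which answers a question of Burago and Kleiner.
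\end{abstract}
\maketitle

\section{Introduction}

By Gromov's theorem on groups of polynomial growth \cite{Gro}, a finitely generated group quasi-isometric to a nilpotent group is virtually nilpotent. By Mal'cev's theorem, it is then virtually a lattice in a simply connected nilpotent Lie group. The classification of these groups up to quasi-isometry would be completed by a long-standing conjecture: two simply connected nilpotent Lie groups are quasi-isometric only if they are isomorphic. See \cite{FM} and \cite[Conjecture 19.114]{Cor}.

In this paper we prove the conjecture when one of the two groups is complex. The other may be any simply connected nilpotent Lie group. We also describe the quasi-isometries: each agrees with an isomorphism, modulo the center, up to an error which grows more slowly than every power of the distance to the identity. We do not prove the conjecture for two arbitrary real groups.

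Earlier work on the conjecture has proceeded by finding invariants. Pansu \cite{Pan1,Pan2} showed that quasi-isometric nilpotent groups have isomorphic associated graded groups. Shalom \cite{Sha} showed that they have the same Betti numbers, and Sauer \cite{Sau} that they have the same real cohomology algebra. Gotfredsen and Kyed \cite{GK} extended this to groups without lattices. Llosa Isenrich, Pallier and Tessera \cite{LPT} used the Dehn function to separate certain groups from their graded groups, and \cite{GLP} gives further families. To our knowledge, these invariants are not known to determine a complex nilpotent group, even among complex groups. For maps between the graded groups themselves, the rigidity caused by a complex structure was found by Reimann and Ricci \cite{RR} for the complex Heisenberg group, and extended by Kleiner, M\"uller and Xie \cite{KMX1,KMX2}. The difficulty is that passing to the graded group erases the terms of the bracket which we need to recover.

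A description of the quasi-isometries also bears on bilipschitz equivalence. Quasi-isometric non-amenable groups are bilipschitz equivalent \cite{Why}. Lamplighter groups and their higher-rank versions show that this fails for amenable groups \cite{Dym,DPT}. Burago and Kleiner \cite{BK} asked whether it can fail for two cocompact lattices in the same connected Lie group; see \cite{DKLL} for the nilpotent case. We show that it can. More precisely, we classify up to bilipschitz equivalence the lattices in any complex nilpotent group with no abelian factor.

Our method shares a multiscale viewpoint with the way Young \cite{You} bounds Dehn functions. He approximates a loop at every dyadic scale, uses scaling maps to reduce the discrepancy between consecutive approximations to a problem of unit size, and adds up the discrepancies. We work with the coordinates of a quasi-isometry, approximating them by affine functions. The fact that the map lifts through a central extension is a statement about the signed areas of loops. At unit size, it forces the coordinates to be holomorphic and hence affine. Adding up the scales leaves an error small enough that the argument can be repeated in the next central extension. We also use Campanato's description of H\"older functions \cite{Cam}, Simon's device of blowing up at the worst scale \cite{Sim}, and the pullback theorem of \cite{KMX1}.

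Section \ref{prelim} fixes notation and collects the summation lemmas. Section \ref{main} contains the main theorem and its proof, apart from a Liouville theorem which is proved in Appendix \ref{app}. Section \ref{apps} gives the applications to finitely generated groups, and Section \ref{concl} discusses what is missing in the real case.

\section{Preliminaries}\label{prelim}

From now on, Lie groups are connected, simply connected and nilpotent, and are identified with their Lie algebras by the exponential map. Homomorphisms and isomorphisms are those of real Lie groups, even when the groups are complex.

Let $G$ have Lie algebra $\fg$. Write $\fg=V_1\oplus\dots\oplus V_c$, where $V_j$ is a complement of the $(j+1)$st term of the lower central series in the $j$th. Let $s_t$ act on $V_j$ by $t^j$. The group laws
$$x*_ty=s_t^{-1}(s_tx\cdot s_ty)$$
converge locally uniformly as $t\to\infty$. The limit is a Carnot group $G_\infty$, of which the $s_t$ are automorphisms. The projection $\pi$ to $V_1\cong\fg/[\fg,\fg]$ is a homomorphism for each of these laws. If the group is complex, we take the $V_j$ to be complex subspaces, so that the limit is a complex group.

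A Euclidean norm on $V_1$ defines a Carnot--Carath\'eodory metric $d$ on $G$, which is quasi-isometric to every left-invariant Riemannian metric. We write $|x|=d(e,x)$, and $B(x,r)$ for closed balls. The corresponding metric for $*_t$ is $d_t(x,y)=t^{-1}d(s_tx,s_ty)$, and the one for $G_\infty$ is $d_\infty$. We will use the following results of Pansu \cite{Pan1,Pan2}; see also \cite{Bre}.

\begin{thm}\label{pansu}
The metrics $d_t$ converge locally uniformly to $d_\infty$. For each $S$, the $d_t$-balls of radius $S$ about $e$, for $t\ge1$, lie in one compact set. Consequently, if $f:G\to H$ is a quasi-isometry, $x_n\in G$ and $r_n\to\infty$, then a subsequence of the maps
$$z\mapsto s_{r_n}^{-1}\big(f(x_n)^{-1}f(x_n\cdot s_{r_n}z)\big)$$
converges locally uniformly to a bilipschitz homeomorphism $F:G_\infty\to H_\infty$.

A bilipschitz homeomorphism $F$ of Carnot groups has a differential $DF(x)$ at almost every point. It is an isomorphism of graded real Lie algebras, bounded independently of $x$. For a left-invariant field $X\in V_1$, the distributional derivative $X(\pi F)$ is $DF(x)X$.
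\end{thm}

We call such a limit $F$ a \emph{blow-down} of $f$. In particular, quasi-isometric groups have the same dimension, and so do their abelianizations.

A function on $G$ is \emph{affine} if it is a constant plus a real-linear function of $\pi(x)$. For a continuous $v:G\to\C$, put
$$E_v(x,r)=\min_{a\text{ affine}}\ \max_{B(x,r)}|v-a|.$$
For a tuple of functions, we take the largest of these numbers, and approximate each component separately. The next lemma adds up approximations over dyadic scales. Its constants depend only on the exponents, so it applies uniformly to all the metrics $d_t$.

\begin{lemma}\label{dyadic}
Let $0<\kappa<1$ and $\delta>0$.
\begin{enumerate}
\item If $|v|\le M$ on $B(x,1)$ and $E_v(x,r)\le Mr^\kappa$ for $r\le1$, then $|v(x)-v(y)|\le CM\,d(x,y)^\kappa$ for $y\in B(x,1)$.
\item If $|v|\le M$ on $B(e,1)$ and $E_v(e,r)\le Mr^{1+\delta}$ for $r\ge1$, then $|v(y)|\le CM(1+|y|)^{1+\delta}$ for all $y$.
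\item If $\kappa+\delta<1$ and $E_v(x,r)\le Mr^\kappa(1+|x|+r)^\delta$ for all $x$ and $r$, then there is a homomorphism $v^0:G\to\C$ such that $D=v-v^0$ satisfies
$$|D(x)-D(y)|\le CM\,d(x,y)^\kappa\big(1+|x|+d(x,y)\big)^\delta.$$
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\ell_r$ be the linear part of a best affine approximation on $B(x,r)$. Since $\pi B(x,r)$ is a Euclidean ball of radius $r$,
$$\|\ell_r-\ell_{2r}\|\le 2E_v(x,2r)/r.$$
Also, for $y\in B(x,r)$,
$$|v(y)-v(x)-\ell_r(\pi y-\pi x)|\le2E_v(x,r).$$
In (1) and (2) we have $\|\ell_1\|\le2M$. Summing the first inequality over powers of $2$ gives $\|\ell_r\|\le CMr^{\kappa-1}$ for dyadic $r\le 1$ in (1), and $\|\ell_r\|\le CMr^\delta$ for dyadic $r\ge1$ in (2). The second inequality finishes both cases.

In (3), the $\ell_{2^jr}$ converge as $j\to\infty$ to a limit $\ell$, and
$$\|\ell_r-\ell\|\le CMr^{\kappa-1}(1+|x|+r)^\delta.$$
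The function $v-\ell\pi$ grows sublinearly, so $\ell$ does not depend on $x$ or $r$. Take $v^0=\ell\pi$ and $r=d(x,y)$.
\end{proof}

Applied to loops, the same summation gives the classical inequality of L.~C.~Young \cite{YoL}.

\begin{lemma}\label{area}
Let $(a,b):[0,L]\to\C^2$ be a closed Lipschitz curve which is $\kappa$-H\"older with constant $M$, where $\kappa>1/2$. Then $|\oint a\,db|\le C_\kappa M^2L^{2\kappa}$.
\end{lemma}
\begin{proof}
Let $c_j$ be the inscribed polygon whose vertices are at the multiples of $2^{-j}L$. Then $c_0$ is a point, and the integrals over the $c_j$ converge to $\oint a\,db$. The polygons $c_j$ and $c_{j+1}$ differ by $2^j$ triangles, each of which contributes at most $CM^2(2^{-j}L)^{2\kappa}$. The sum over $j$ converges.
\end{proof}

We call a function on $G$ \emph{slow} if it is $O((1+|x|)^\delta)$ for every $\delta>0$. A differential form is slow if its coefficients in a left-invariant frame are slow. Polynomials in slow functions are slow. The distance to $e$ and the norm of the exponential coordinates are each bounded by a polynomial in the other, so a map to a nilpotent group is slow in one sense if and only if it is slow in the other.

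Let $\theta$ be the left Maurer--Cartan form of $H$. A smooth map $h:G\to H$ is \emph{tame} if $h^*\theta$ is slow. Recall that $A=h^*\theta$ satisfies
\begin{equation}\label{mc}
dA(X,Y)+[A(X),A(Y)]=0,
\end{equation}
and that $A$ determines $h$ once $h(e)$ is given. We will need two elementary facts.

\begin{lemma}\label{smooth}
Every quasi-isometry $f:G\to H$ is at bounded distance from a smooth map $h$ with $h^*\theta$ bounded.
\end{lemma}
\begin{proof}
Use Riemannian distances. Let $\xi_1,\xi_2,\dots$ be a maximal $1$-separated subset of $G$. Let $\chi_j$ be left translates of one bump function, with $\chi_j=1$ on the $2$-ball about $\xi_j$ and $\chi_j=0$ outside the $3$-ball. Start with $h=f$, and at step $j$ replace $h$ by
$$f(\xi_j)\exp\big((1-\chi_j)\log(f(\xi_j)^{-1}h)\big).$$
Each unit ball is affected by boundedly many steps, so $h$ stays at bounded distance from $f$. One of those steps makes $h$ constant on the ball. The later ones keep it smooth there, with a uniformly bounded derivative.
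\end{proof}

\begin{lemma}\label{primitive}
If a left-invariant $2$-form $\zeta$ on $G$ has a slow primitive, it has a left-invariant primitive.
\end{lemma}
\begin{proof}
Let $\zeta=da$ with $a$ slow. For left-invariant fields $X$ and $Y$,
$$\zeta(X,Y)=Xa(Y)-Ya(X)-a([X,Y]).$$
Take the weighted average of this identity against a nonnegative function which is $1$ on the Riemannian $R$-ball, vanishes outside the $2R$-ball, and is $1/R$-Lipschitz. Left-invariant fields preserve volume, and the two balls have comparable volumes. Integration by parts therefore shows that the averages of the first two terms tend to $0$ as $R\to\infty$.

So $\zeta=\lim da_R$, where $a_R$ is the left-invariant form whose coefficients are the averages of those of $a$. The forms with left-invariant primitives make up a finite-dimensional vector space, which is closed.
\end{proof}

\section{Main Theorem}\label{main}

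If $s$ is a Lipschitz function from $H$ to its center with small Lipschitz constant, then $x\mapsto x\,s(x)$ is a quasi-isometry. So the central coordinates of a quasi-isometry need not be close to affine. For complex groups, all the other coordinates are.

\begin{thm}\label{mainthm}
Let $G$ and $H$ be simply connected nilpotent Lie groups, and suppose that $H$ is complex. Let $f:G\to H$ be a quasi-isometry. Then there is an isomorphism $\alpha:G\to H$ of real Lie groups such that, for every $\delta>0$,
$$d\big(f(x),\,\alpha(x)Z(H)\big)=O\big((1+|x|)^\delta\big).$$
\end{thm}

The plan is to straighten $f$ modulo smaller and smaller ideals. At each stage, the next central extension provides a $1$-form $\gamma$, built from the coordinates that have not yet been straightened, whose integral over a loop hardly changes when the loop is translated. We first describe the limiting situation in which the integral does not change at all. We then transfer the result to $f$ by scaling.

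Write $V\cong\fh/[\fh,\fh]$ for the first layer of $H$. It is a complex vector space. A $1$-form $\gamma$ on $G_\infty$ has \emph{invariant periods} if $\oint_{gc}\gamma=\oint_c\gamma$ for all $g\in G_\infty$ and all loops $c$ made of finitely many segments of horizontal lines.

\begin{prop}\label{liouville}
Let $F:G_\infty\to H_\infty$ be a bilipschitz homeomorphism. Let $\lambda_1,\dots,\lambda_l,p_1,q_1,\dots,p_m,q_m$ be linearly independent complex-linear forms on $V$, where $l,m\ge0$. Put
$$\Lambda_i=\lambda_i\pi F,\qquad P_k=p_k\pi F,\qquad Q_k=q_k\pi F.$$
Suppose that the $\Lambda_i$ are affine. Let $w_1,\dots,w_l:G_\infty\to\C$ be continuous and $O((1+|x|)^{1+\delta})$ for some $\delta<1$. If
$$\sum_kP_k\,dQ_k-\sum_iw_i\,d\Lambda_i$$
has invariant periods, then all the $P_k$, $Q_k$ and $w_i$ are affine.
\end{prop}

The proof is in Appendix \ref{app}.

By Lemma \ref{smooth}, we may assume that $f$ is smooth and $f^*\theta$ is bounded. We may also assume that $f(e)=e$, since a left translate of an isomorphism is at bounded distance from a conjugate of it. Put $u=\pi f$. This is a Lipschitz map $G\to V$.

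A \emph{system} for $f$ consists of linearly independent complex-linear forms $\lambda_1,\dots,\lambda_l,p_1,q_1,\dots,p_m,q_m$ on $V$, homomorphisms $\Lambda_i:G\to\C$, and smooth functions $w_i:G\to\C$ with slow differentials, subject to two conditions. Put
$$P_k=p_ku,\qquad Q_k=q_ku,\qquad\gamma=\sum_kP_k\,dQ_k-\sum_iw_i\,d\Lambda_i.$$
We require that for every $\delta>0$ there is a $C$ for which the following hold.
\begin{enumerate}
\item[(S1)] Each function $D=\lambda_iu-\Lambda_i$ satisfies
$$|D(x)-D(y)|\le C(1+d(x,y))^{2/3}(1+|x|+|y|)^\delta.$$
\item[(S2)] If $T\ge1$, $c$ is a horizontal loop of length $L\le T$, and $c$ and $gc$ both lie in $B(e,T)$, then
$$\Big|\oint_{gc}\gamma-\oint_c\gamma\Big|\le CLT^\delta.$$
\end{enumerate}

\begin{lemma}\label{blowup}
Given a system, let $v$ be the tuple of all the $P_k$, $Q_k$ and $w_i$. Let $\kappa,\delta>0$ with $\kappa+\delta<1$, and assume that $\kappa>1/2$ or $m=0$. Then there is a $C$ such that
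$$E_v(x,r)\le Cr^\kappa(1+|x|+r)^\delta\qquad\text{for all $x\in G$ and $r>0$.}$$
\end{lemma}
\begin{proof}
Write $T=1+|x|+r$. Since $dv$ is slow, $E_v(x,r)\le CrT^{\delta/2}$. So, for $\epsilon>0$, the number
$$M_\epsilon=\sup_{x,r}\frac{E_v(x,r)}{(r^\kappa+\epsilon r)T^\delta}$$
is finite. It is enough to bound it independently of $\epsilon$. Suppose instead that $M_{\epsilon_n}\to\infty$. Choose $x_n$ and $r_n$ at which the quotient is at least $M_{\epsilon_n}/2$, and put $E_n=E_v(x_n,r_n)$ and $T_n=1+|x_n|+r_n$. Then
$$\tfrac12M_{\epsilon_n}r_n^\kappa T_n^\delta\le E_n\le Cr_nT_n^{\delta/2}.$$
It follows that
\begin{equation}\label{scales}
r_n\to\infty,\qquad r_n\ge T_n^{\delta/2}\ \text{ for large $n$},\qquad T_n^\delta/E_n\to0.
\end{equation}

We now rescale. Let $\psi_n(z)=x_n\cdot s_{r_n}z$, which multiplies $d_{r_n}$-distances by $r_n$. Put $\tau_n=E_n/r_n$. Subtracting the best affine approximation on $B(x_n,r_n)$, write
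\begin{equation}\label{split}
v\circ\psi_n=\text{constant}+r_n\big(v_n^0+\tau_n\tilde v_n\big).
\end{equation}
Here $v_n^0$ is linear in $\pi z$, we have $|\tilde v_n|\le1$ on the unit ball of $d_{r_n}$, and $E_{\tilde v_n}(e,1)=1$. By the choice of $x_n$ and $r_n$, if $d_{r_n}(e,z)\le S$, then
$$E_{\tilde v_n}(z,\rho)\le2\max(\rho^\kappa,\rho)(1+S+\rho)^\delta\qquad\text{for all }\rho>0.$$
By Lemma \ref{dyadic}(2) and (1), the $\tilde v_n$ are uniformly $O((1+d_{r_n}(e,z))^{1+\delta})$, and uniformly $\kappa$-H\"older for $d_{r_n}$ on each ball. After passing to a subsequence, they converge locally uniformly to a continuous map $\tilde v$ on $G_\infty$ which is $O((1+|z|)^{1+\delta})$. Since $E_{\tilde v_n}(e,1)=1$, \emph{the limit $\tilde v$ is not affine}. We will contradict this.

Denote the components of $v^0_n$ and $\tilde v_n$ by $P_n^0,\tilde P_n$ and so on, suppressing the indices $k$ and $i$. The linear functions $P_n^0$ and $Q_n^0$ are bounded, because $u$ is Lipschitz. Passing to a further subsequence, we may assume that they converge to $P^0$ and $Q^0$, that $\tau_n\to\tau\in[0,\infty]$, and that the rescalings of $f$ at $(x_n,r_n)$ converge to a blow-down $F$. The maps
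$$u_n=(u\psi_n-u(x_n))/r_n$$
are uniformly Lipschitz and converge to $\pi F$. By (S1), with exponent $\delta/12$, and by (\ref{scales}), we have $\lambda u_n-\Lambda=O(r_n^{-1/6})$ on bounded sets. Hence $\lambda\pi F=\Lambda$.

Let $c$ be a loop in $G_\infty$ made of finitely many horizontal segments, and let $g\in G_\infty$. Start at the same point as $c$ and follow the same horizontal increments, using the law $*_{r_n}$. The resulting path closes up to within $o(1)$. Adding a short geodesic gives horizontal loops $c_n$ of bounded length which converge uniformly to $c$. Their translates $g*_{r_n}c_n$ converge to $gc$.

Apply (S2) to the images of these two loops under $\psi_n$, with $T$ a fixed multiple of $T_n$. The two integrals of $\gamma$ differ by $O(r_nT_n^\delta)$, which is $o(r_n^2\tau_n)$ by (\ref{scales}). Now substitute (\ref{split}). Constants contribute nothing to the integrals. A form $a\,db$ with $a$ and $b$ linear has the same integral over both loops. Dividing by $r_n^2\tau_n$ and integrating by parts, we find that the integrals of
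\begin{equation}\label{gamman}
\sum\big(\tilde P_n\,dQ_n^0-\tilde Q_n\,dP_n^0\big)-\sum\tilde w_n\,d\Lambda+\tau_n\sum\tilde P_n\,d\tilde Q_n
\end{equation}
over $c_n$ and over $g*_{r_n}c_n$ differ by $o(1)$. There are three cases.

Suppose that $\tau=0$. The last sum in (\ref{gamman}) is either empty or, by Lemma \ref{area}, has bounded integrals. So the form
$$\sum\big(\tilde P\,dQ^0-\tilde Q\,dP^0\big)-\sum\tilde w\,d\Lambda$$
has invariant periods. Moreover, $P^0=p\pi F$ and $Q^0=q\pi F$ by (\ref{split}). Apply Proposition \ref{liouville} with no quadratic part, taking all of $\lambda,p,q$ as the forms $\lambda_i$, and $\tilde w,\tilde Q,-\tilde P$ as the functions $w_i$. It shows that $\tilde v$ is affine.

Suppose that $\tau=\infty$. The functions $\tau_n\tilde P_n$ and $\tau_n\tilde Q_n$ are uniformly Lipschitz and locally uniformly bounded, since $u$ is Lipschitz. So $\tilde P=\tilde Q=0$, and the last term of (\ref{gamman}) has integrals $O(1/\tau_n)$. Thus $\sum\tilde w\,d\Lambda$ has invariant periods. By Proposition \ref{liouville}, $\tilde v$ is again affine.

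Finally, suppose that $0<\tau<\infty$. Multiplying (\ref{gamman}) by $\tau_n$ and restoring the linear parts of $P$ and $Q$, we see that the two integrals of
$$\sum(pu_n)\,d(qu_n)-\tau_n\sum\tilde w_n\,d\Lambda$$
differ by $o(1)$. These Stieltjes integrals pass to the limit, since the functions converge uniformly along the loops and the $qu_n$ have uniformly bounded variation. By Proposition \ref{liouville}, the functions $p\pi F$, $q\pi F$ and $\tilde w$ are affine. By (\ref{split}), so is $\tilde v$.

In every case we have reached a contradiction.
\end{proof}

Applying the lemma twice removes the restriction on $\kappa$.

\begin{prop}\label{affine}
In any system, each of the functions $P_k$, $Q_k$, $w_i$ is the sum of a homomorphism $G\to\C$ and a slow function.
\end{prop}
\begin{proof}
By Lemmas \ref{blowup} and \ref{dyadic}(3), we can write $P_k=P_k^0+D_k$ and $Q_k=Q_k^0+D_k'$, where $P_k^0$ and $Q_k^0$ are homomorphisms. The remainders satisfy the estimate of Lemma \ref{dyadic}(3) whenever $\kappa>1/2$, $\delta>0$ and $\kappa+\delta<1$. The decomposition does not depend on the exponents, because the remainders are sublinear. Taking $\kappa=2/3$ shows that $D_k$ and $D'_k$ satisfy the inequality in (S1).

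For a loop of length $L\le T$ in $B(e,T)$, Lemma \ref{area} gives
$$\Big|\oint D_k\,dD_k'\Big|\le CL^{2\kappa}T^{2\delta}\le CLT^{2\kappa-1+2\delta}.$$
The last exponent can be made as small as we like. Modulo exact forms,
$$\gamma=\sum P_k^0\,dQ_k^0+\sum D_k\,dD_k'-\Big(\sum w_i\,d\Lambda_i+\sum D_k'\,dP_k^0-\sum D_k\,dQ_k^0\Big).$$
The integral of the first sum over a loop is unchanged by translation. So the expression in parentheses satisfies (S2).

We therefore have a new system with no quadratic part. Its linear forms are $\lambda_i,p_k,q_k$, its homomorphisms are $\Lambda_i,P_k^0,Q_k^0$, and its functions are $w_i,D_k',-D_k$. Apply Lemmas \ref{blowup} and \ref{dyadic}(3) to it, with $\kappa=\delta$ arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
For an ideal $I$ of $\fh$, write $H/I$ for the corresponding quotient group. Call a complex ideal $I$ \emph{good} if there is a tame map $h:G\to H$ such that $h(e)=e$, the function $d(h(x),f(x))$ is slow, and $h$ modulo $I$ is a homomorphism $G\to H/I$. The ideal $\fh$ is good, with $h=f$. Let $I$ be a good ideal of least dimension, and fix $h$.

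We first lift the homomorphism by one step. Let $\fq=\fh/[\fh,I]$, in which $I/[\fh,I]$ is central. Let $A$ be $h^*\theta$ modulo $[\fh,I]$. Modulo $I$, the form $A$ is left-invariant. So $A=\alpha+a$, where $\alpha:\fg\to\fq$ is linear and $a$ is a slow form with values in $I/[\fh,I]$. By (\ref{mc}), $da$ is left-invariant. By Lemma \ref{primitive}, we can change $\alpha$ so that $da=0$. Then $\alpha$ satisfies (\ref{mc}), so it is a homomorphism. Writing $a=ds$ with $s(e)=0$, we obtain
\begin{equation}\label{shear}
h=\alpha\cdot\exp s\quad\text{in }H/[\fh,I],\qquad s:G\to I/[\fh,I],\qquad ds\text{ slow}.
\end{equation}

Next we show that $I$ is central. Suppose not. Since $\fh$ is nilpotent, there is a nonzero complex-linear form $\sigma$ on $[\fh,I]$ which vanishes on $[\fh,[\fh,I]]$. Put
$$b(x,y)=\sigma([x,y])\quad(x\in\fh,\ y\in I),\qquad I'=\{y\in I: b(\fh,y)=0\}.$$
Then $[\fh,I]\subset I'\subsetneq I$, so $I'$ is a smaller complex ideal. We will prove that it is good.

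By the Jacobi identity, $b([\fh,\fh],I)=0$. So $y\mapsto b(\cdot,y)$ embeds $I/I'$ in $V^*$. The pairing $b$ also induces an alternating form on $I/I'$. Choose a basis $z_1,\dots,z_l$ of its radical, and complete it by a symplectic basis $y_1,y_1',\dots,y_m,y'_m$ with $b(y_k,y_k')=1$. The forms
$$\lambda_i=b(\cdot,z_i),\qquad p_k=b(\cdot,y_k'),\qquad q_k=-b(\cdot,y_k)$$
on $V$ are linearly independent. Write
$$s=\s u m_iw_iz_i+\sum_k(a_ky_k+a_k'y_k')\quad\text{modulo }I'.$$
The $\lambda_i$ vanish on the image of $I$. So, by (\ref{shear}), the function $\Lambda_i=\lambda_i\pi h=\lambda_i\pi\alpha$ is a homomorphism, and $\lambda_iu-\Lambda_i$ is slow. This gives (S1). Similarly,
$$\hat P_k:=p_k\pi h=p_k\pi\alpha+a_k,\qquad\hat Q_k:=q_k\pi h=q_k\pi\alpha+a_k'.$$

The algebra $\fh/\ker\sigma$ is a central extension of $\fq$ by $\C$. Choose a linear splitting, and let $\omega$ be the resulting cocycle on $\fq$. It equals $b$ when its second argument lies in $I/[\fh,I]$. Let $\beta$ be the $\C$-component of $h^*\theta$ modulo $\ker\sigma$. This is a slow form. By (\ref{mc}),
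$$-d\beta(X,Y)=\omega\big(\alpha X+ds(X),\,\alpha Y+ds(Y)\big).$$
Expanding, and writing $\eta,\eta'$ for left-invariant $2$-forms, we get
\begin{align*}
-d\beta&=\eta+\sum d\Lambda_i\wedge dw_i\\
&\qquad+\sum\big(d(p_k\pi\alpha)\wedge da_k'+da_k\wedge d(q_k\pi\alpha)+da_k\wedge da_k'\big)\\
&=\eta'+\sum d\Lambda_i\wedge dw_i+\sum d\hat P_k\wedge d\hat Q_k.
\end{align*}
The functions $\hat P_k-P_k$ and $\hat Q_k-Q_k$ are slow, and
$$d\hat P_k\wedge d\hat Q_k-dP_k\wedge dQ_k=d\big((\hat P_k-P_k)\,d\hat Q_k-(\hat Q_k-Q_k)\,dP_k\big).$$
Hence there is a slow form $\beta'$ such that $d(\gamma+\beta')$ is left-invariant. By Stokes' theorem, the integral of $\gamma+\beta'$ over a loop is unchanged by left translation. This gives (S2), so we have a system.

By Proposition \ref{affine}, each of $w_i$, $a_k$, $a_k'$ is a homomorphism plus a slow function. That is, $s=s^0+s^1$ modulo $I'$, where $s^0:G\to I/I'$ is a homomorphism, $s^1$ and $ds^1$ are slow, and $s^1(e)=0$. Lift $s^1$ to $I$ by a linear splitting, and put $h'=h\cdot\exp(-s^1)$. The form $h'^*\theta$ is a polynomial in $h^*\theta$, $s^1$ and $ds^1$, so $h'$ is tame. The distance from $h'$ to $f$ is slow. Modulo $I'$ we have $h'=\alpha\cdot\exp s^0$, which is a homomorphism because $I/I'$ is central in $\fh/I'$. So $I'$ is good, contrary to the choice of $I$.

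Thus $I$ is central, and (\ref{shear}) holds in $H$ itself. It remains to make $\alpha$ invertible. Let $U$ be the image of $I$ in $V$. Modulo $U$, the difference $u-\pi\alpha$ is slow. So if $F$ is a blow-down of $f$ with $x_n=e$, then $\pi F$ agrees modulo $U$ with the linear map $\fg/[\fg,\fg]\to V$ induced by $\alpha$. That linear map is therefore onto $V/U$.

The spaces $\fg/[\fg,\fg]$ and $V$ have the same real dimension. So we can add to $\alpha$ a linear map $\fg/[\fg,\fg]\to I$ which makes the induced map to $V$ bijective. Since $I$ is central, the new $\alpha$ is still a homomorphism, and it still agrees with $h$ modulo the center. A homomorphism of nilpotent Lie algebras which is onto modulo commutators is onto. As $\dim\fg=\dim\fh$, it is an isomorphism.
\end{proof}

\section{Applications and Examples}\label{apps}

For finitely generated groups, the theorem takes the following form.

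\begin{cor}\label{groups}
Let $\Gamma$ be a lattice in a simply connected complex nilpotent Lie group $H$. A finitely generated group is quasi-isometric to $\Gamma$ if and only if it has a subgroup of finite index isomorphic to a lattice in $H$.
\end{cor}
\begin{proof}
Lattices in $H$ are cocompact, which gives one implication. Conversely, a group quasi-isometric to $\Gamma$ has polynomial growth. By \cite{Gro} and Mal'cev's theorem, it has a subgroup of finite index which is a lattice in a simply connected nilpotent Lie group $G$. Then $G$ is quasi-isometric to $H$, and Theorem \ref{mainthm} applies.
\end{proof}

Every rational nilpotent Lie algebra $\fk$ gives examples. The real Lie algebra underlying $\fk\otimes\C$ has the rational form $\fk\otimes\Q(i)$, so the corresponding group has lattices. More generally, the corollary applies to the integer points of any unipotent group over a totally imaginary number field. The groups of upper unitriangular matrices over $\Z[i]$ are a special case.

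We next consider bilipschitz equivalence for word metrics.

\begin{cor}\label{bilip}
Let $H$ be a simply connected complex nilpotent Lie group with $Z(H)\subset[H,H]$. Two lattices $\Gamma,\Gamma'\subset H$ are bilipschitz equivalent if and only if
$$\covol(\Gamma')/\covol(\Gamma)=|\det\alpha|$$
for some automorphism $\alpha$ of the real Lie algebra underlying $\fh$.
\end{cor}
\begin{proof}
A bilipschitz bijection $\Gamma\to\Gamma'$ extends to a quasi-isometry $f$ of $H$. Let $\alpha$ be given by Theorem \ref{mainthm}. Let $\alpha_\infty$ be the automorphism it induces on $H_\infty$, which has the same determinant. Since $\pi$ kills the center, $\pi f-\pi\alpha$ is slow. So every blow-down $F$ with $x_n=e$ satisfies $\pi F=\pi\alpha_\infty$. A horizontal path from $e$ is determined by its projection, so $F=\alpha_\infty$. Thus $s_t^{-1}fs_t\to\alpha_\infty$ locally uniformly.

Let $B$ be a Euclidean ball about the origin of $\fh$, and let $\epsilon>0$. For large $t$, the map $f$ injects $\Gamma\cap s_tB$ into $\Gamma'\cap s_t((1+\epsilon)\alpha_\infty B)$. The number of points of $\Gamma$ in $s_tB$ is asymptotic to $\vol(s_tB)/\covol(\Gamma)$, and likewise for $\Gamma'$. This is because a bounded fundamental domain shrinks to a point under $s_t^{-1}$. Letting $\epsilon\to0$ gives
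$$\covol(\Gamma')\le|\det\alpha|\covol(\Gamma).$$
The inverse bijection has blow-down $\alpha_\infty^{-1}$, and gives the opposite inequality.

The converse is a standard marriage argument. After replacing $\Gamma$ by $\alpha(\Gamma)$, the two lattices have bounded fundamental domains $\Delta$ and $\Delta'$ of equal volume. Join $g\in\Gamma$ to $g'\in\Gamma'$ when $g\Delta$ meets $g'\Delta'$. This bipartite graph is locally finite, and comparing volumes verifies Hall's condition on both sides. A perfect matching is a bijection which moves points a bounded distance, so it is bilipschitz.
\end{proof}

The answer to the question of Burago and Kleiner follows.

\begin{cor}\label{bk}
There is a torsion-free nilpotent group of Hirsch length $16$ in which any two subgroups of different finite index fail to be bilipschitz equivalent. In particular, two cocompact lattices in the same connected Lie group need not be bilipschitz equivalent.
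\end{cor}
\begin{proof}
Dixmier and Lister \cite{DL} constructed an $8$-dimensional nilpotent Lie algebra $\fk$ over $\Q$ all of whose derivations are nilpotent. Let $\fh=\fk\otimes\C$, and let $\Gamma$ be a lattice in $H$. The complex derivations of $\fh$ are linear combinations of derivations of $\fk$, so they have trace zero. In particular, $\fh$ has no abelian direct factor, which means that $Z(H)\subset[H,H]$.

The complexification of the real Lie algebra $\fh$ is the direct sum of two ideals, each isomorphic to $\fh$. The two diagonal blocks of a derivation of this sum are derivations of the ideals. Hence every real derivation of $\fh$ has trace zero.

The real automorphism group of $\fh$ is a real algebraic group, so it has finitely many components. The homomorphism $|\det|$ is trivial on the identity component, and is therefore trivial. By Corollary \ref{bilip}, lattices of different covolume in $H$ are not bilipschitz equivalent. This applies to the subgroups of finite index in $\Gamma$.
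\end{proof}

\section{Conclusion}\label{concl}

The complex structure matters in the argument because it makes Proposition \ref{liouville} true. The real version of that proposition is false: if $\Lambda$ is a real linear coordinate and $w$ is any continuous function of $\Lambda$, then $w\,d\Lambda$ is exact. The description of quasi-isometries in Theorem \ref{mainthm} fails as well. Every area-preserving bilipschitz map of the plane lifts to a bilipschitz map of the real Heisenberg group.

So the conjecture for real groups cannot be proved by showing that a given quasi-isometry is close to an isomorphism. An induction like ours would have to replace the map at each stage by a different one, while keeping its lift to the remaining extensions. We do not know how to do this.

In the complex case, we do not know the exact size of the error in Theorem \ref{mainthm}. The proof loses an arbitrarily small power at each stage, and it is natural to ask whether a power of $\log|x|$ suffices.

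\appendix
\section{A Liouville theorem for complex Carnot groups}\label{app}

Here we prove Proposition \ref{liouville}. Let $N=H_\infty$, with Lie algebra $\fn$ and first layer $V$. The differential of $F$ at any point where it exists and is invertible identifies $G_\infty$ with $N$. We will choose this point as needed. Being affine does not depend on the choice.

Write $V\otimes\C=V^{1,0}\oplus V^{0,1}$, and extend real-linear maps to the complexification. A complex-linear form on $V$ then vanishes on $V^{0,1}$. The fields in $V^{0,1}$ generate all the left-invariant fields of type $(0,1)$, so a distribution which they annihilate is a holomorphic function. Exponential coordinates are holomorphic, and a coordinate on the $j$th layer is homogeneous of degree $j$. By the classical Liouville theorem, a bounded holomorphic function on $N$ is constant, and one which is $O((1+|x|)^{1+\delta})$ with $\delta<1$ is affine.

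Suppose that $\gamma$ is a form as in the proposition, with invariant periods. For $g\in N$, let $\gamma^g$ be its pullback by left translation, and use the same notation for functions. Then $\gamma^g-\gamma$ has zero integral over polygonal horizontal loops. Integrating it along polygonal horizontal paths from $e$ defines a function $\phi_g$. Any two points are joined by such a path of length comparable to their distance \cite[Lemma 1.40]{FS}. So $\phi_g$ is locally Lipschitz, and
\begin{equation}\label{phi}
X\phi_g=\gamma^g(X)-\gamma(X)\qquad(X\in V\otimes\C)
\end{equation}
in the sense of distributions.

\begin{lemma}\label{linear}
Proposition \ref{liouville} holds when $m=0$.
\end{lemma}
\begin{proof}
Under our identification, $\Lambda_i$ has linear part $\lambda_i$. So (\ref{phi}) reads
$$X\phi_g=-\sum_i(w_i^g-w_i)\lambda_i(X).$$
Taking $X\in V^{0,1}$ shows that $\phi_g$ is holomorphic. Choose $X_j\in V^{1,0}$ with $\lambda_i(X_j)=\delta_{ij}$. Then $w_j^g-w_j=-X_j\phi_g$ is holomorphic too, and by its growth it is affine.

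Fix $j$ and put $w=w_j-w_j(e)$. We have shown that
$$w(gx)=w(g)+w(x)+b(g,x),$$
where $b(g,x)$ is linear in $\pi x$. Comparing linear parts in $w^{gg'}-w=(w^g-w)^{g'}+(w^{g'}-w)$ shows that $b$ is additive in $g$. It is continuous, so it is linear in $\pi g$. Hence $t^2b(g,x)=b(s_tg,s_tx)=O(t^{1+\delta})$ as $t\to\infty$. So $b=0$, and $w$ is a homomorphism.
\end{proof}

For the general case we use the following special case of the pullback theorem of Kleiner, M\"uller and Xie \cite{KMX1}. A left-invariant form has \emph{weight} $k$ if $s_t^*$ multiplies it by $t^k$. Let $\nu$ be the weight of the volume form of $N$.

\begin{thm}\label{pullback}
Let $F:N\to N$ be a Lipschitz map of a Carnot group. Let $\Omega$ and $\beta$ be closed left-invariant forms whose degrees add up to $\dim_\R N-1$ and whose weights add up to $\nu-1$. Then, for every $\psi\in C_c^\infty(N)$,
$$\int_NDF(x)^*\Omega\wedge d(\psi\beta)=0.$$
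\end{thm}

Let $Z$ be the intersection of $V$ with the center of $\fn$. Then $\fn=Z\oplus\fn'$, where $\fn'$ is a complex Carnot algebra with no nonzero central element in its first layer. The next lemma follows the treatment of products and of complexified groups in \cite{KMX1,KMX2}. We give the proof because we must allow an abelian factor.

\begin{lemma}\label{modz}
If $F:N\to N$ is a bilipschitz homeomorphism, then $\pi F$ is affine modulo $Z$.
\end{lemma}
\begin{proof}
We may assume that $\fn'\ne0$. Let $\mathcal A$ be the algebra of real-linear maps $S$ of $\fn'$ which preserve the grading and satisfy $S[x,y]=[Sx,y]=[x,Sy]$. For $S,S'\in\mathcal A$,
$$[SS'x,y]=[S'x,Sy]=[x,S'Sy]=[S'Sx,y].$$
So $SS'-S'S$ maps the first layer to central elements of the first layer, and thus kills it. The first layer generates, so $\mathcal A$ is commutative. A finite-dimensional commutative real algebra is a product of local algebras, and each of these has at most two square roots of $-1$. So $\mathcal A$ has only finitely many, say $J_1,\dots,J_r$.

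Let $\fn_j^\pm\subset\fn'\otimes\C$ be the $\pm i$-eigenspaces of $J_j$. They are graded ideals. Since the $J_j$ commute, $\fn'\otimes\C$ is the direct sum of their joint eigenspaces. If $j\ne k$, then $\fn_k^+\cap\fn_j^-$ is a nonzero graded direct factor. It has dimension at least $2$, since a one-dimensional factor would be central and would lie in the first layer.

Let $\Omega_j$ be the pullback to $\fn\otimes\C$ of a nonzero form of top degree on $\fn_j^+$. It is closed. Let $\Omega$ be the corresponding form for the given complex structure $J$ of $\fn'$. The differential $DF(x)$ preserves $Z$, so it induces an automorphism of $\fn'=\fn/Z$. This automorphism pulls $J$ back to one of the $J_j$. Thus
$$DF(x)^*\Omega=\sum_ja_j(x)\Omega_j,$$
where the $a_j$ are bounded and measurable, and exactly one of them is nonzero at almost every point.

Fix $j$, and let $Y$ be a horizontal vector in $\fn_j^-$ or in $Z$. Let $\beta$ be the contraction with $Y$ of $\overline{\Omega}_j\wedge\vol_Z$. It is the pullback of a form of codegree one on the nilpotent algebra $\fn_j^-\oplus(Z\otimes\C)$, so it is closed. The degrees and weights of $\Omega$ and $\beta$ are those required by Theorem \ref{pullback}.

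If $k\ne j$, then $\Omega_k\wedge\beta=0$. Indeed, $\Omega_k$ and $\overline\Omega_j$ have at least two linear factors in common, and contraction removes only one factor from each term. On the other hand, $\Omega_j\wedge d\psi\wedge\beta$ is a nonzero constant times $(Y\psi)\vol$. Theorem \ref{pullback} therefore gives $Ya_j=0$.

So $a_j$ is independent of the $Z$-coordinate and is holomorphic for $J_j$. Being bounded, it is constant. It follows that $J$ pulls back to the same $J_j$ at almost every point. Now let $\ell$ be a complex-linear form on $V$ which vanishes on $Z$. The function $\ell\pi F$ is independent of the $Z$-coordinate, holomorphic for $J_j$, and Lipschitz. Hence it is affine.
\end{proof}

\begin{proof}[Proof of Proposition \ref{liouville}]
The complex-linear forms $\ell$ on $V$ for which $\ell\pi F$ is affine make up a vector space. Let $Y\subset V$ be its annihilator, so that $\ell\pi F$ is affine exactly when $\ell$ vanishes on $Y$. The $\lambda_i$ vanish on $Y$, and $Y\subset Z$ by Lemma \ref{modz}. The real subspace $Y_0=DF(x)^{-1}Y$ does not depend on $x$, because it is the common kernel of the linear parts of these affine functions. It is central.

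Put $\omega=\sum p_k\wedge q_k$. We claim that $\omega(Y,Y)=0$.

Let $y\in Y_0$, and let $X$ be a complex horizontal vector with $d\Lambda_i(X)=0$ for all $i$. The functions $w_i$ drop out of $\gamma(y)$ and $\gamma(X)$. The fields $y$ and $X$ commute. So, for Lipschitz functions $P$ and $Q$,
$$y(P\,XQ)-X(P\,yQ)=(yP)(XQ)-(XP)(yQ)$$
as distributions. This is clear for smooth functions, and follows in general by convolving on the left with a mollifier, which commutes with left-invariant fields. Now use (\ref{phi}) and $yX\phi_g=Xy\phi_g$. We find that the function
$$x\mapsto\omega\big(DF(x)y,\,DF(x)X\big)$$
agrees almost everywhere with each of its left translates. It is therefore almost everywhere constant.

By bilinearity, we can choose a point $x_0$ at which all these functions take their constant values. Use $DF(x_0)$ to identify $G_\infty$ with $N$. Then $Y_0=Y$, and every $X\in V^{0,1}$ satisfies $d\Lambda_i(X)=0$. For such $X$, and for $y\in Y$, we get
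$$\omega\big(DF(x)y,DF(x)X\big)=\omega(y,X)=0\quad\text{almost everywhere.}$$
As $y$ ranges over $Y$, so does $DF(x)y$. So for every $y'\in Y$, the Lipschitz function $\omega(y',\pi F(x))$ is annihilated by $V^{0,1}$. It is holomorphic, and hence affine. By the definition of $Y$, the form $\omega(y',\cdot)$ vanishes on $Y$. This proves the claim.

The image of $Y$ under $(p,q):V\to\C^{2m}$ is thus isotropic, and lies in a Lagrangian subspace. A complex-linear symplectic change of the $p_k$ and $q_k$ changes $\gamma$ by an exact form. So we may assume that every $p_k$ vanishes on $Y$, which means that every $P_k$ is affine. Modulo an exact form,
$$\gamma=-\sum_kQ_k\,dP_k-\sum_iw_i\,d\Lambda_i.$$
Lemma \ref{linear}, applied to the forms $\lambda_i,p_k$ and the functions $w_i,Q_k$, completes the proof.
\end{proof}

\end{document}
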